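\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}\newcommand{\bq}{\mathbf q}\newcommand{\bJ}{\mathbf J}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\God}{God}

\begin{document}

\title[Hydrodynamic limit with interfaces]{Multidimensional Conservation Laws with Discontinuous Fluxes and Hydrodynamic Limit for Particle Systems with Interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{35L65, 60K35, 82C22}
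\keywords{discontinuous flux, interface condition, measure-valued solutions, hydrodynamic limit, attractive particle systems}

\begin{abstract}
We determine which entropy solutions of
\[
\partial_t\rho+\operatorname{div}F_{\iota(t,x)}(\rho)=0,\qquad x\in\R^d,\quad d\ge2,
\]
are selected by attractive particle systems whose rates jump across hypersurfaces. The fluxes need not be monotone, convex or genuinely nonlinear. The interfaces may be curved and may move, the rates are not mollified, and the dynamics at an interface is an arbitrary local attractive rule. We prove that the hydrodynamic limit exists for all times. It is the unique entropy solution for a complete $L^1$-dissipative germ, which depends only on the microscopic rule and on the normal to the interface. Conversely, for exclusion-type systems and a coordinate hyperplane, every complete $L^1$-dissipative germ is a limit of germs selected in this way. The main step shows that two stationary interface layers stay asymptotically independent when they are driven by the same noise.
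\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the Cauchy problem
\begin{equation}\label{pde}
\partial_t\rho+\operatorname{div}F_{\iota(t,x)}(\rho)=0,\qquad \rho|_{t=0}=\rho_0,\qquad x\in\R^d,
\end{equation}
where $\iota$ divides space-time into phases, each with its own flux $F_i$. For planar data and $F_i=\lambda_ih\,e_1$, it reduces to
\begin{equation}\label{1d}
\partial_t\rho+\partial_x(\lambda(x)h(\rho))=0
\end{equation}
with a piecewise constant speed $\lambda$.

When the fluxes are not monotone, the Kruzkov inequalities inside the phases do not determine the solution. Many inequivalent interface conditions restore uniqueness; see \cite{AMV,AP,CG}. Andreianov-Karlsen-Risebro \cite{AKR} organized them by their \emph{germs}, the sets of admissible pairs of traces. See \cite{AC} for the description by an interface flux and \cite{CDDG} for uniqueness in several dimensions. The equation itself gives no reason to prefer one germ to another.

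Chen-Even-Klingenberg \cite{CEK} proposed to let statistical mechanics decide, and asked which entropy solution a hydrodynamic limit selects. They treated the one-dimensional zero range process with a mollified speed. Its flux is monotone, its inhomogeneous invariant measures are explicit, and the limit is the solution of Audusse-Perthame \cite{AP}. For non-monotone fluxes, the results known to us are also one-dimensional. Sepp\"al\"ainen \cite{Se}, Georgiou-Kumar-Sepp\"al\"ainen \cite{GKS} and Butt-Georgiou-Scalas \cite{BGS} treat the totally asymmetric simple exclusion process with discontinuous rates. Bahadoran \cite{B04} treats a local blockage when the flux, truncated at the capacity of the blockage, is unimodal. In several dimensions, the limit is known for constant rates (Rezakhanlou \cite{Re}), for smooth rates (Covert-Rezakhanlou \cite{CR}), and in domains with reservoirs (Bahadoran \cite{B12}).

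Here we answer the question for sharp interfaces in every dimension $d\ge2$. Theorem \ref{main} states that the hydrodynamic limit exists and is the unique solution of \eqref{pde} whose traces satisfy
\begin{equation}\label{cond}
f_-(\rho_-)=A(\rho_-,\rho_+;n)=f_+(\rho_+).
\end{equation}
In this condition $n$ is the space-time normal, $f_\pm$ are the normal fluxes on the two sides, and $A$ is the asymptotic current through a \emph{flat} interface with normal $n$. Theorem \ref{converse} is a converse: up to closure, the functions $A$ that occur are exactly those of the complete $L^1$-dissipative germs. Thus the hydrodynamic limit singles out the class of \cite{AKR}, and no smaller closed class.

The proofs in \cite{Re,CR,B12,CEK} compare the system with reference processes whose densities are known and deterministic. No such process is available at a general interface, and in several dimensions there is no height function to replace it. We compare instead two unknown stationary states of a flat interface. The microscopic $L^1$-contraction requires that they be driven by the same noise, whereas the doubling of variables requires that their densities be independent. We reconcile these requirements at distance $D$ from the interface by means of blocks of side $\ell=\kappa\sqrt D$. Such blocks are small enough to be in local equilibrium, because the total entropy dissipation per unit area is finite. They are also large enough not to feel the noise, which contributes a variance of order $D/\ell^d$. This is where $d\ge2$ is used.

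In Section 2, we prove a reduction theorem for measure-valued solutions with interface states. In Section 3, we record the facts on germs that we need. In Section 4, we prove the hydrodynamic limit, and in Section 5 its converse. We do not treat one-dimensional lattices, unbounded occupation numbers, or rates that vary inside a phase. The converse is proved for exclusion-type systems and a coordinate hyperplane.

\section{Notion and reduction of measure-valued solutions with interface states}

Write $Q=[0,\infty)\times\R^d$ and $z=(t,x)$. Let $I$ be a finite set and let $\iota:Q\to I$ be measurable. We assume:
\begin{itemize}
\item[(H0)] There is a closed set $\Sigma$ with $\cH^d(\Sigma)=0$ such that every point of $Q\setminus\Sigma$ has a neighborhood $U$ of one of two kinds. Either $\iota$ is constant on $U$; or $U\subset\{t>0\}$ is cut by a $C^1$ hypersurface into two parts $U^\pm$, on each of which $\iota$ is constant. In the second case, the unit normal $n=(n_0,n')$ pointing into $U^+$ satisfies $n'\ne0$.
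\end{itemize}
The union of these hypersurfaces is denoted by $\Gamma$, and integrals over $\Gamma$ are taken with respect to $\cH^d$. Corners and junctions of several phases belong to $\Sigma$.

The fluxes $F_i:[0,K]\to\R^d$ are Lipschitz and vanish at $0$ and $K$. Set
\[
\mathbf F_i(a)=(a,F_i(a)),\qquad \bq_i(a,b)=\sgn(a-b)\big(\mathbf F_i(a)-\mathbf F_i(b)\big).
\]
On $\Gamma$ we label the two phases by $\pm$ and write $f_\pm=\mathbf F_\pm\cdot n$ and $q_\pm=\bq_\pm\cdot n$. These functions are Lipschitz in the densities. We denote by $\mathcal P$ the set of probability measures on $[0,K]$, with the Wasserstein distance $W_1$. Test functions are nonnegative, $C^1$ and compactly supported.

\subsection{Notion of measure-valued solutions}

\begin{definition}\label{mv}
A measurable map $\pi:Q\to\mathcal P$ is a measure-valued solution of \eqref{pde} if the following hold for all $k\in[0,K]$.

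{\rm(i)} For test functions supported where $\iota$ is constant, equal to $i$,
\begin{equation}\label{in}
\int\la\pi_z,\bq_i(\cdot,k)\ra\cdot\nabla\varphi\,dz+\int|\rho_0(x)-k|\,\varphi(0,x)\,dx\ge0 .
\end{equation}

{\rm(ii)} Every point of $\Gamma$ has a neighborhood $U$, with measurable \emph{interface states} $\tau^\pm:\Gamma\cap U\to\mathcal P$ independent of $k$, such that for test functions supported in $U$,
\begin{equation}\label{bd}
\int_{U^\pm}\la\pi_z,\bq_\pm(\cdot,k)\ra\cdot\nabla\varphi\,dz\pm\int_\Gamma\la\tau^\pm_z,q_\pm(\cdot,k)\ra\,\varphi\ge0 .
\end{equation}
\end{definition}

The coupling between the two sides is expressed by the bilinear form
\[
\mathfrak D(\tau,\tilde\tau)=\la\tau^+\otimes\tilde\tau^+,q_+\ra-\la\tau^-\otimes\tilde\tau^-,q_-\ra,\qquad \tau=(\tau^-,\tau^+),\ \tilde\tau=(\tilde\tau^-,\tilde\tau^+).
\]
We identify a point $k=(k_-,k_+)$ with the pair $(\delta_{k_-},\delta_{k_+})$.

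\subsection{Reduction of measure-valued solutions}

The proof below is DiPerna's doubling of variables \cite{DiP}, with boundary terms in the spirit of \cite{Ot,Sz}.

\begin{theorem}\label{kato}
Let $\pi,\tilde\pi$ be measure-valued solutions with data $\rho_0,\tilde\rho_0$. Assume that their interface states satisfy $\mathfrak D(\tau_z,\tilde\tau_z)\le0$ for a.e. $z\in\Gamma$. Then, for every test function on $Q$,
\begin{equation}\label{K}
\int\la\pi_z\otimes\tilde\pi_z,\bq_{\iota(z)}\ra\cdot\nabla\varphi\,dz+\int|\rho_0-\tilde\rho_0|\,\varphi(0,x)\,dx\ge0 .
\end{equation}
\end{theorem}

\begin{proof}
\emph{Step 1.} Fix $\delta>0$ and a point of $\Gamma$ with normal $e$. Write $y=(y',y_e)$ for the components orthogonal and parallel to $e$. Take $U$ so small that $\Gamma\cap U$ is a graph over $e^\perp$ with slope at most $\delta/4$. Let $\alpha$ and $\theta$ be smooth probability densities, supported in the unit ball of $e^\perp$ and in $[1,2]$ respectively, and put
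\[
\omega_\eps(y)=\eps^{-d}\alpha(y'/\eps)\,(\delta\eps)^{-1}\theta(y_e/\delta\eps).
\]
Let $\varphi$ be supported in $U$. For small $\eps$, if $z\in\overline{U^+}\cap\operatorname{supp}\varphi$, then $z+\operatorname{supp}\omega_\eps\subset U^+$.

Use the function $\varphi(z)\omega_\eps(\tilde z-z)$ twice. First use it in \eqref{bd} for $\pi$, and integrate $k$ against $\tilde\pi_{\tilde z}\,d\tilde z$. Then use it in \eqref{in} for $\tilde\pi$, and integrate $k$ against $\pi_z\,dz$ over $U^+$. The derivatives of $\omega_\eps$ cancel in the sum, which gives
\begin{equation}\label{dbl}
\int_{U^+}\!\int\omega_\eps(y)\la\pi_z\otimes\tilde\pi_{z+y},\bq_+\ra\cdot\nabla\varphi(z)\,dy\,dz
+\int_\Gamma\varphi(z)\!\int\omega_\eps(y)\la\tau^+_z\otimes\tilde\pi_{z+y},\bq_+\cdot n(z)\ra\,dy\ge0 .
\end{equation}

\emph{Step 2.} For $z\in\Gamma$, use in \eqref{bd} for $\tilde\pi$ the function
\[
z+y\mapsto\eps^{-d}\alpha(y'/\eps)\int_{y_e/\delta\eps}^\infty\theta .
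\]
Its derivative along $e$ is $-\omega_\eps$. Its tangential gradient has $L^1(U^+)$ norm $O(\delta)$, and $|n-e|\le\delta$. Hence, for every $k$,
\[
\int\omega_\eps(y)\la\tilde\pi_{z+y},\bq_+(\cdot,k)\cdot n(z)\ra\,dy
\le\int_{\tilde z\in\Gamma}\eps^{-d}\alpha\Big(\frac{\tilde z'-z'}\eps\Big)\la\tilde\tau^+_{\tilde z},q_+(\cdot,k)\ra+C\delta .
\]
Insert this in \eqref{dbl} and let $\eps\to0$. By the continuity of translations in $L^1$,
\[
\int_{U^+}\la\pi\otimes\tilde\pi,\bq_+\ra\cdot\nabla\varphi+\int_\Gamma\la\tau^+\otimes\tilde\tau^+,q_+\ra\varphi\ge-C\delta\int_\Gamma\varphi .
\]
Adding the analogous inequality on $U^-$ and using $\mathfrak D\le0$, we get \eqref{K} up to the error $C\delta\int_\Gamma\varphi$.

\emph{Step 3.} Step 1, without its boundary term, proves \eqref{K} near interior points of a phase. Near points of $\{t=0\}\setminus\Sigma$, Steps 1--2 apply with the flat boundary $t=0$ and the states $\delta_{\rho_0},\delta_{\tilde\rho_0}$. A partition of unity and the limit $\delta\to0$ give \eqref{K} when $\operatorname{supp}\varphi\cap\Sigma=\emptyset$.

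Finally, $\Sigma\cap\operatorname{supp}\varphi$ can be covered by finitely many balls with $\sum r_j^d$ arbitrarily small. So there are cutoffs which vanish near this set, tend to $1$ a.e., and have gradients tending to $0$ in $L^1$. Since $\bq_i$ is bounded, \eqref{K} follows.
\end{proof}

\begin{theorem}[Reduction]\label{red}
If in addition $\rho_0=\tilde\rho_0$, then $\pi_z=\tilde\pi_z=\delta_{\rho(z)}$ a.e., for some function $\rho$.
\end{theorem}

\begin{proof}
We have $|\bq_i(a,b)|\le C|a-b|$. Letting $\varphi$ in \eqref{K} approximate the indicator of a backward cone, we get $\iint|a-b|\,\pi_z(da)\tilde\pi_z(db)=0$ a.e.
\end{proof}

\section{Germs and entropy solutions}

Fix two phases and a normal $n$. Let $\God_\pm(a,b)$ be the Godunov flux, equal to $\min_{[a,b]}f_\pm$ for $a\le b$ and to $\max_{[b,a]}f_\pm$ for $a\ge b$. The notions in this section come from \cite{AC,AKR}.

\begin{definition}\label{germ}
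A \emph{germ} is a set $G\subset[0,K]^2$ which contains $(0,0)$ and $(K,K)$ and satisfies $\mathfrak D(k,\tilde k)\le0$ for all $k,\tilde k\in G$. It is \emph{complete} if for every $u\in[0,K]^2$ there is $k\in G$ with
\begin{equation}\label{fan}
\God_-(u_-,k_-)=f_-(k_-),\qquad \God_+(k_+,u_+)=f_+(k_+).
\end{equation}
\end{definition}

Taking $\tilde k=(0,0)$ and $\tilde k=(K,K)$ shows that $f_-(k_-)=f_+(k_+)$ on $G$.

\begin{lemma}\label{A}
Let $G$ be a complete germ.

{\rm(i)} The value $A_G(u)=f_\pm(k_\pm)$ does not depend on the choice of $k\in G$ in \eqref{fan}. The \emph{interface flux} $A_G$ is nondecreasing in $u_-$, nonincreasing in $u_+$, and Lipschitz with a constant depending only on $f_\pm$.

{\rm(ii)} Let $G^*=\{u:f_-(u_-)=A_G(u)=f_+(u_+)\}$. Then $u\in G^*$ if and only if $\mathfrak D(u,k)\le0$ for all $k\in G$. Moreover, $G^*$ is a complete germ containing $G$, with the same interface flux.
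\end{lemma}

\begin{proof}
(i) Put $y=n\cdot z$. By \eqref{fan}, the Riemann fans joining $u_-$ to $k_-$ and $k_+$ to $u_+$ lie in $\{y\le0\}$ and $\{y\ge0\}$. Together they form a solution $\rho^u(t,y)$ for the flat interface, with states $k$. It is unique by Theorem \ref{red}, and
\[
\int_0^\infty(\rho^u(1,y)-u_+)\,dy=f_+(k_+)-f_+(u_+).
\]
So $A_G$ is well defined.

The functions $\rho^u$ are weak solutions across $y=0$. Together with \eqref{K}, this shows that $\rho^u$ is nondecreasing in $u$. Let $c$ be a Lipschitz constant of $f_\pm$, and increase $u_-$ by $h>0$. The mass balances on $(0,c)$ and $(-c,0)$ at time $1$ show that $A_G$ increases by an amount in $[0,2ch]$. The variable $u_+$ is treated in the same way.

(ii) Clearly $G\subset G^*$. For $u,v\in G^*$, monotonicity gives
\begin{equation}\label{mono}
\mathfrak D(u,v)=\big(\sgn(u_+-v_+)-\sgn(u_--v_-)\big)\big(A_G(u)-A_G(v)\big)\le0 .
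\end{equation}
Conversely, if $k$ satisfies \eqref{fan}, then $\mathfrak D(u,k)=|f_+(u_+)-A_G(u)|+|f_-(u_-)-A_G(u)|$. The remaining assertions follow.
\end{proof}

\begin{definition}\label{es}
Suppose that a complete germ, with interface flux $A(\cdot\,;n)$, is given for each pair of phases and each $n$. An \emph{entropy solution} of \eqref{pde} is a function $\rho:Q\to[0,K]$ such that $\delta_\rho$ is a measure-valued solution with Dirac interface states $(\rho_-,\rho_+)$ satisfying \eqref{cond} a.e. on $\Gamma$.
\end{definition}

By \eqref{mono} and Theorem \ref{red}, there is at most one entropy solution.

\section{Hydrodynamic limit for particle systems with interfaces}

\subsection{The particle system and the main theorem}

Configurations are elements $\eta$ of $\{0,\dots,K\}^{\Z^d}$, and $S_x\eta=\eta(x+\cdot)$. Write $B_\ell=[-\ell,\ell]^d\cap\Z^d$, and let $\eta^\ell(x)$ be the average of $\eta$ over $x+B_\ell$, with $\eta^\ell=\eta^\ell(0)$.

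As in \cite{BGRS}, the dynamics is built from local maps. Fix a window $\Lambda=B_R$. A \emph{move} is a map $w$ of $\{0,\dots,K\}^\Lambda$ into itself which preserves the coordinatewise order and the number of particles. We are given rates $c(w,p)\ge0$ indexed by patterns of phases $p\in I^\Lambda$. The move $w$ is applied in $x+\Lambda$ at rate $c(w,p)$, where $p$ is the current pattern in $x+\Lambda$. We write $c_i(w)$ for the rate of the constant pattern $i$, and call the corresponding homogeneous process \emph{phase $i$}. Our assumptions concern the homogeneous processes only:
\begin{itemize}
\item[(H1)] For each $\rho\in[0,K]$, phase $i$ has a shift-invariant product invariant measure $\nu^i_\rho$ of density $\rho$. The marginals increase stochastically with $\rho$, and have full support for $0<\rho<K$.
\item[(H2)] In each phase there is a set of steps $v$ for which the elementary jump, which sends a particle from $0$ to $v$ whenever $\eta(0)>0$ and $\eta(v)<K$, has positive rate. For every $x\in\Z^d$, either $x$ or $-x$ is a sum of such steps.
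\end{itemize}
Irreducible finite-range exclusion processes are examples. So are the misanthrope processes of \cite{CR,Re} with bounded occupation and nondegenerate rates: a jump of rate $b(\eta(0),\eta(v))$ is a combination of the moves ``jump if $b\ge$ a given level''. The flux of phase $i$ is
\[
F_i(\rho)=\nu^i_\rho(j_i),\qquad j_i(\eta)=\sum_wc_i(w)\sum_{y\in\Lambda}y\,\big(w\eta(y)-\eta(y)\big).
\]
By monotone coupling, $F_i$ is Lipschitz. It vanishes at $0$ and $K$.

Let $V$ be uniform on $[0,1]^d$ and put $z_N=z_N(t,x)=(t,x+V)/N$. At microscopic time $t$, site $x$ has phase $\iota(z_N)$. The random shift $V$ avoids accidental alignments of $\Gamma$ with lattice planes, and it gives the exact identity
\begin{equation}\label{leb}
N^{-d-1}\,\E\int_0^\infty\sum_x\varphi(z_N)\,dt=\int_Q\varphi\,dz .
\end{equation}
Let $\rho_0:\R^d\to[0,K]$ be measurable. Given $V$, the initial variables $\eta_0(x)$ are independent, with the equilibrium marginal of their phase at density $\rho_0((x+V)/N)$.

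\begin{theorem}[Hydrodynamic limit]\label{main}
Let $d\ge2$ and assume {\rm(H1)--(H2)}. For each pair of phases and each $n$ with $n'\neq0$, there is a complete germ $\mathcal G(n)$, determined by the rates, with the following property. For every $\iota$ satisfying {\rm(H0)} and every $\rho_0$, problem \eqref{pde} has a unique entropy solution $\rho$ for these germs. For every test function $\varphi$,
\begin{equation}\label{strong}
\lim_{\ell\to\infty}\limsup_{N\to\infty}N^{-d-1}\,\E\int_0^\infty\sum_x\varphi(z_N)\,\big|\eta^\ell_t(x)-\rho(z_N)\big|\,dt=0 .
\end{equation}
For every $t\ge0$ and $J\in C_c(\R^d)$, in probability,
\begin{equation}\label{weak}
N^{-d}\sum_xJ(x/N)\,\eta_{Nt}(x)\longrightarrow\int J(x)\rho(t,x)\,dx ,
\end{equation}
where $\rho$ is taken weakly continuous in time.
\end{theorem}

Applied to a flat interface and Riemann data $u$, the theorem identifies $A(u;n)=A_{\mathcal G(n)}(u)$ as the asymptotic particle current through that interface.

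\subsection{The entropy inequality at microscopic level}

We construct all processes from the same marked Poisson clocks, one for each site and move. A ring is executed when its mark is below the current rate. Since moves are local and rates are bounded, the set of sites influenced within time $t$ by a given site has expected diameter at most $C(1+t)$.

For a pair $(\eta,\xi)$, let $\Delta_w(y)=|w\eta-w\xi|(y)-|\eta-\xi|(y)$. We have $w(\eta\vee\xi)\ge w\eta\vee w\xi$ and $w(\eta\wedge\xi)\le w\eta\wedge w\xi$, and mass is conserved. As in \cite{CT}, it follows that
\begin{equation}\label{ct}
\sum_{y\in\Lambda}\Delta_w(y)\le0 .
\end{equation}
Define the microscopic entropy flux
\[
\bJ_i(\eta,\xi)=\Big(|\eta-\xi|(0),\ \sum_wc_i(w)\sum_{y\in\Lambda}y\,\Delta_w(y)\Big).
\]
Let $\Phi(t,x)\ge0$ be a compactly supported weight. Suppose that both processes use the rates $c_i$ in every window that meets its support. Dynkin's formula and \eqref{ct} give
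\begin{multline}\label{micro}
\E\sum_x\Phi(0,x)|\eta_0-\xi_0|(x)+\E\int_0^\infty\sum_x\Big\{\partial_t\Phi(t,x)\,|\eta_t-\xi_t|(x)\\
+\sum_{w,y}c_i(w)\big(\Phi(t,x+y)-\Phi(t,x)\big)\Delta_w(y)(S_x\eta_t,S_x\xi_t)\Big\}dt\ge0 .
\end{multline}
Up to a Taylor remainder, the expression in braces is $\nabla\Phi\cdot\bJ_i(S_x\eta_t,S_x\xi_t)$.

The next lemma is classical for exclusion and misanthrope processes \cite{Li,Re}.

\begin{lemma}\label{bulk}
Every shift-invariant stationary measure of phase $i$ has the form $\int\nu^i_\rho\,\sigma(d\rho)$ with $\sigma\in\mathcal P$. Under a shift-invariant stationary measure of the coupled process,
\[
\E\,\bJ_i=\E\,\bq_i(\rho(\eta),\rho(\xi))=\E\,\bq_i(\eta^\ell,\xi^\ell)+O(\ell^{-d/2}),
\]
where $\rho(\eta)=\lim_\ell\eta^\ell$.
\end{lemma}

\begin{proof}
Stationarity of $\E|\eta-\xi|(0)$ forces equality in \eqref{ct}, almost surely, for all moves of positive rate. Suppose that $\eta-\xi$ takes opposite signs at two sites. Join them by a directed path, using (H2). With positive probability, elementary jumps pack the particles of both configurations at the end of the path before any other move interferes. Packed configurations are ordered, so one of these jumps makes \eqref{ct} strict. This is a contradiction. Hence $\eta\le\xi$ or $\eta\ge\xi$ almost surely.

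Given a shift-invariant stationary measure, couple it with $\nu^i_k$ and take a Ces\`aro limit in time. Then $\eta\ge\xi$ on $\{\rho(\eta)>k\}$ and $\eta\le\xi$ on $\{\rho(\eta)<k\}$. Since $\nu^i_k$ is ergodic and continuous in $k$, the law of $\eta$ given $\rho(\eta)$ is $\nu^i_{\rho(\eta)}$.

Finally, $\bJ_i=(\eta(0)-\xi(0),j_i(\eta)-j_i(\xi))$ when $\eta\ge\xi$, because moves preserve the order. Averaging over space gives the formula.
\end{proof}

We now describe what is seen near a flat interface with normal $n$. In the \emph{environment $s$}, site $x$ at time $t$ has phase $\pm$ according to the sign of $s+n\cdot(t,x)$. Thus $s$ is the signed distance from the origin to the interface. Let $P^s_t$ be the evolution from time $0$ to time $t$ in this environment. Fix a smooth nondecreasing function $\chi$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and put $\theta_D(s)=\chi'(s/D)/D$.

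\begin{definition}\label{layer}
A \emph{layer} is a measurable family $(\mu_s)_{s\in\R}$ of laws of configurations such that
\[
S_x\mu_s=\mu_{s+n'\cdot x},\qquad \mu_sP^s_t=\mu_{s+n_0t}\qquad\text{for all }x\text{ and a.e. }(s,t).
\]
The limit points of $\int\theta_D(\pm s-s_0)\mu_s\,ds$, as $D\to\infty$ with arbitrary $s_0\ge0$, are shift-invariant and stationary for phase $\pm$. They are therefore of the form $\int\nu^\pm_\rho\,\sigma^\pm(d\rho)$. We call these measures $\sigma^\pm$ the \emph{far states} of the layer.

A pair $\tau\in\mathcal P^2$ is \emph{admissible} if there is a layer all of whose far states satisfy
\begin{equation}\label{dom}
\la\tau^+,q_+(\cdot,k)\ra\le\la\sigma^+,q_+(\cdot,k)\ra,\qquad \la\tau^-,q_-(\cdot,k)\ra\ge\la\sigma^-,q_-(\cdot,k)\ra\qquad\text{for all }k .
\end{equation}
Finally, $\mathcal G(n)$ is the set of admissible pairs of Dirac masses.
\end{definition}

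The following proposition is the heart of the proof.

\begin{proposition}[Dissipativity]\label{diss}
Let $d\ge2$. Any two admissible pairs satisfy $\mathfrak D(\tau,\tilde\tau)\le0$.
\end{proposition}

\subsection{Proof of Proposition \ref{diss}}

Let $\mu$ and $\tilde\mu$ be layers associated with $\tau$ and $\tilde\tau$. Constants may depend on $n$. Steps 1--3 apply to either layer.

\emph{Step 1: Finite dissipation.} Let $X_{x,y}$ exchange the occupation numbers at $x$ and $y$. Let $d_H$ be the Hellinger distance, and put
\[
\mathcal E(s)=\sum_{j=1}^dd_H(\mu_s,X_{0,e_j}\mu_s)^2 .
\]
We claim that
\begin{equation}\label{finite}
\int_\R\mathcal E(s)\,ds<\infty .
\end{equation}
We use Holley's free energy argument \cite{Ho}. Run the process from $\mu_s$ in the environment $s$ for a time $m$. Let $\bar\nu_t$ be the product measure on $B_m$ whose marginal at $x$ is that of $\nu^\pm_{K/2}$, according to the phase of $(t,x)$. Let $h_t$ be the density of the law of $\eta_t|_{B_m}$ with respect to $\bar\nu_t$. The entropy $\int h_t\log h_t\,d\bar\nu_t$ lies in $[0,Cm^d]$. It jumps by at most $C$ when a site changes phase, which happens at most once per site. Between these times, its derivative is a sum over moves of the terms $\E[c\log(h_t(\eta')/h_t(\eta))]$, where $\eta'$ is the configuration after the move.

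At each time, $O(m^{d-1})$ windows meet $B_m$ without being contained in $B_m$ and in one phase. Each contributes at most $C$, because $\log a\le a$ and the $\bar\nu_t$-weights of $\eta$ and $\eta'$ are comparable. For the other windows we use
\[
a\log(b/a)\le b-a-(\sqrt b-\sqrt a)^2 .
\]
The terms $b-a$ add up to $\int h_t\sum_xg_\pm(S_x\eta)\,d\bar\nu_t$. Here $g_\pm$ is the local function obtained by applying to $1$ the $\nu^\pm_{K/2}$-adjoint of the generator of the moves in $\Lambda$. Expand $g_\pm$ in an orthonormal product basis. By invariance of $\nu^\pm_{K/2}$, the coefficients of the translates of each basis element sum to zero. So $g_\pm$ is a finite sum of differences $g\circ S_y-g$ of local functions, and the sum over $x$ is $O(m^{d-1})$. Altogether,
\[
\int_0^m\sum_{x,w}c_\pm(w)\int\big(\sqrt{h_t(\eta')}-\sqrt{h_t(\eta)}\big)^2d\bar\nu_t\,dt\le Cm^d,
\]
where the sum runs over the windows contained in $B_m$ and in one phase.

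An exchange along a step of (H2) is a succession of at most $K$ elementary jumps or their reversals. A nearest-neighbor exchange is a bounded product of such exchanges. Inside one phase, exchanges preserve $\bar\nu_t$. Let $\mathcal E_W$ be defined like $\mathcal E$, from the marginals on a finite set $W$. The distance $d_H$ is bounded and decreases under projection. Hence, for $m$ large and a.e. $s$,
\[
\int_0^m\sum_{x\in B_{m/2}}\mathcal E_W\big(s+n\cdot(t,x)\big)\,dt\le Cm^d,
\]
with $C$ independent of $W$ and $s$. Integrating over $|s|\le(d+2)m$ gives $\int_{-m}^m\mathcal E_W\le C$. Letting $m\to\infty$ and then $W\uparrow\Z^d$ proves \eqref{finite}.

\emph{Step 2: Blocks of side $\kappa\sqrt D$ are in local equilibrium.} Fix $\kappa\ge1$ and set $\ell=\lceil\kappa\sqrt D\rceil$. In this step and the next, $\vartheta_D$ is any probability density bounded by $C/D$ and supported in $\{D/2\le|s|\le3D\}$. We claim that
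\begin{equation}\label{two}
\limsup_{D\to\infty}\int\vartheta_D(s)\,\mu_s\big(|\eta^{\ell_0}-\eta^\ell|\big)\,ds\le C\ell_0^{-d/2}\qquad\text{for all }\kappa,\ell_0 .
\end{equation}
This is the two-block estimate of \cite{GPV}. The point is that \eqref{finite} allows $\kappa$ to be arbitrarily large.

Let $y\in B_\ell\setminus B_{2\ell_0}$, and expand the square of
\[
\eta^{\ell_0}(0)-\eta^{\ell_0}(y)=|B_{\ell_0}|^{-1}\sum_{x\in B_{\ell_0}}\big(\eta(x)-\eta(x+y)\big).
\]
The diagonal terms contribute $O(\ell_0^{-d})$. An off-diagonal term changes sign under some $X_{x,x+y}$, so its mean is at most $C\,d_H(\mu_s,X_{x,x+y}\mu_s)$. This exchange is a product of $O(\ell)$ nearest-neighbor exchanges. By the triangle inequality and shift covariance, the $\vartheta_D$-average of this distance is at most
\[
C\ell\Big(\frac1D\int_{|s|\ge D/4}\mathcal E\Big)^{1/2}\le C\kappa\Big(\int_{|s|\ge D/4}\mathcal E\Big)^{1/2}\longrightarrow0 .
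\]
Averaging over $y$ proves \eqref{two}.

\emph{Step 3: Blocks of side $\kappa\sqrt D$ do not feel the noise.} Let $\E_s$ refer to the process started from $\mu_s$ in the environment $s$, and write $s_t=s+n_0t$. We claim that, for $M\ge1$, $t\le MD$ and $D$ large,
\begin{equation}\label{var}
\int\vartheta_D(s_t)\,\E_s\operatorname{Var}\big(\eta^\ell_t\,\big|\,\eta_0\big)\,ds\le\frac{CM^2D}{\ell^d}\le\frac{CM^2}{\kappa^2}.
\end{equation}
The second inequality holds because $d\ge2$.

For the first, we use the Poincar\'e inequality for Poisson processes \cite[Theorem 18.7]{LP}. It bounds the variance of a functional by the mean square of its change under the insertion of one point, integrated against the intensity. Fix the time, the move and the mark of the inserted ring. Let $\delta_x(y)$ be the resulting change in $\eta_t(y)$ when the ring is at site $x$. By \eqref{ct}, $\sum_y|\delta_x(y)|\le K|\Lambda|$. So the squared change in $\eta^\ell_t$ is at most $C\ell^{-2d}\sum_{y\in B_\ell}|\delta_x(y)|$.

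For each $y\in B_\ell$, shift covariance gives
\[
\sum_x\int\vartheta_D(s_t)\,\E_s|\delta_x(y)|\,ds=\int\E_s\sum_{x}\vartheta_D(s_t-n'\cdot x)\,|\delta_0(y-x)|\,ds .
\]
The function $\delta_0$ is supported in a ball whose radius $r$ can be chosen to depend only on the clocks, with $\E r\le C(1+t)$. The sum on the right is at most $C/D$, and it vanishes unless $|s_t|\le C(D+r)$. So the right side is at most $CM$. Summing over $y$ and integrating over the time of the inserted ring proves \eqref{var}.

\emph{Step 4: The entropy balance of two layers.} Suppose first that $n_0=0$ and $n'\cdot\Z^d=a\Z$ for some $a>0$. Then the environment is the same for all $s$ in an interval $(ja,ja+a)$. In this case we replace $\tilde\mu_s$ by its average over that interval. The result is a layer with the same far states.

In all cases, fix $M\ge1$ and $\delta_0\in(0,1)$, and let $\delta$ be uniform on $[0,\delta_0]$. Given $s$ and $\delta$, draw $\eta_0$ from $\mu_s$ and $\tilde\eta_0$ from $\tilde\mu_{s+\delta}$, \emph{independently}. Run them with the \emph{same} clocks, in the environments $s$ and $s+\delta$. From now on $\E_s$ refers to this pair. Put
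\[
I(t)=\int\big(1-\chi(|s_t|/D)\big)\,\E_s|\eta_t-\tilde\eta_t|(0)\,ds\ \in[0,4KD].
\]
Differentiate $I$, use shift covariance to center each move at the origin, and apply \eqref{ct}, as in \eqref{micro}. The two patterns in $\Lambda$ differ only for a set of $s$ of measure $O(\delta_0)$. The Taylor remainder is $O(1/D)$. Integrating over $[0,MD]$, we obtain
\begin{equation}\label{bal}
\mathcal J_+-\mathcal J_-\le\frac CM+C\delta_0+\frac CD,\qquad
\mathcal J_\pm=\frac1{MD}\int_0^{MD}\!\!\int\theta_D(\pm s_t)\,\E_s\big[\bJ_\pm(\eta_t,\tilde\eta_t)\cdot n\big]\,ds\,dt .
\end{equation}

\emph{Step 5: Factorization of the fluxes.} We write $\approx$ for equality up to an error that vanishes in the iterated limit $D\to\infty$, $D'\to\infty$, $\ell_0\to\infty$, $\kappa\to\infty$, with $M$ and $\delta_0$ fixed. The parameter $D'$ appears in Step 6.

The averaged law of the pair that defines $\mathcal J_+$ has only shift-invariant stationary limit points as $D\to\infty$. By Lemma \ref{bulk}, we may replace $\bJ_+\cdot n$ by $q_+(\eta_t^{\ell_0},\tilde\eta_t^{\ell_0})$. The laws of $\eta_t$ and $\tilde\eta_t$ are $\mu_{s_t}$ and $\tilde\mu_{s_t+\delta}$. So by \eqref{two} we may replace $\ell_0$ by $\ell$.

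By \eqref{var}, the variables $\eta_t^\ell$ and $\tilde\eta_t^\ell$ are close to their conditional expectations given $\eta_0$ and $\tilde\eta_0$ respectively. Given $s$ and $\delta$, these conditional expectations are independent. Let $\beta_s$ and $\tilde\beta_s$ be the laws of $\eta^\ell$ under $\mu_s$ and $\tilde\mu_s$. Since $q_+$ is Lipschitz, we conclude that
\begin{equation}\label{fact}
\mathcal J_+\approx\int\theta_D(s)\,\la\beta_s\otimes\bar\beta_s,q_+\ra\,ds,\qquad \bar\beta_s=\frac1{\delta_0}\int_0^{\delta_0}\tilde\beta_{s+\delta}\,d\delta .
\end{equation}

\emph{Step 6: Comparison with the far states.} We first check that
\begin{equation}\label{slow}
W_1(\bar\beta_{s+h},\bar\beta_s)\to0\quad\text{as }\ell\to\infty,\ \text{uniformly in $s$ and in bounded $h$.}
\end{equation}
A shift by $x$ changes $\eta^\ell$ by $O(|x|/\ell)$. An evolution for a time $t$ changes it by $O(t/\ell)$ in mean. There are three cases.
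\begin{itemize}
\item If $n_0\ne0$, the second estimate gives \eqref{slow}.
\item If $n'\cdot\Z^d$ is dense, use the first estimate and the fact that $s\mapsto\bar\beta_s$ is Lipschitz with constant $C/\delta_0$.
\item Otherwise, use the first estimate and the fact that $\tilde\beta_s$ is constant on the intervals of Step 4.
\end{itemize}

By \eqref{slow}, $\bar\beta_s\approx\int\theta_{D'}(s'-s)\tilde\beta_{s'}\,ds'$. By \eqref{two}, on average in $s$, this measure is close to the law of $\eta^{\ell_0}$ under $\int\theta_{D'}(s'-s)\tilde\mu_{s'}\,ds'$. By Definition \ref{layer} and compactness, when $D'$ is large this law is within $C\ell_0^{-d/2}$ of a far state of $\tilde\mu$, uniformly in $s\ge0$. In the same way, $\int\theta_D(s)\beta_s\,ds$ is close to a far state of $\mu$.

Now apply \eqref{dom} twice in \eqref{fact}. First apply it to $\tilde\tau$, with $k$ distributed according to $\beta_s$. Then apply it to $\tau$, with $k$ distributed according to $\tilde\tau^+$. Up to vanishing errors,
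\[
\mathcal J_+\ge\int\theta_D(s)\la\beta_s\otimes\tilde\tau^+,q_+\ra\,ds\ge\la\tau^+\otimes\tilde\tau^+,q_+\ra .
\]
Symmetrically, $\mathcal J_-\le\la\tau^-\otimes\tilde\tau^-,q_-\ra$ up to vanishing errors. Hence \eqref{bal} gives $\mathfrak D(\tau,\tilde\tau)\le C/M+C\delta_0$. Letting $M\to\infty$ and $\delta_0\to0$ completes the proof. \qed

\subsection{Existence of measure-valued solutions}

\begin{proposition}\label{exist}
Every sequence $N\to\infty$ has a subsequence along which the measures
\[
N^{-d-1}\,\E\int_0^\infty\sum_x\delta_{(z_N,S_x\eta_t)}\,dt
\]
converge vaguely to $dz\int\nu^{\iota(z)}_\rho\,\pi_z(d\rho)$. Here $\pi$ is a measure-valued solution whose interface states are admissible a.e. on $\Gamma$.
\end{proposition}

\begin{proof}
For each phase $i$ and each rational $k$, let $\xi$ be the stationary process of phase $i$ with law $\nu^i_k$, driven by the same clocks as $\eta$. Couple $\xi_0(x)$ and $\eta_0(x)$ monotonically at the sites of phase $i$. We use one diagonal subsequence for all $i$, all rational $k$, and countably many charts of $\Gamma$. The inequalities obtained below extend to all $k$ by continuity.

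\emph{Step 1: Inside a phase.} Form the same measures for the pair $(\eta,\xi)$. By \eqref{leb}, a limit has the form $dz\,\bar\mu_z$. A bounded shift of $(t,x)$ changes $z_N$ by $O(1/N)$. Hence, for a.e. $z$ in phase $i$, the measure $\bar\mu_z$ is shift-invariant and stationary for the coupled process. Lemma \ref{bulk} defines $\pi_z$ and gives
\[
\bar\mu_z(\bJ_i)=\la\pi_z,\bq_i(\cdot,k)\ra .
\]
Take $\Phi=\varphi(z_N)$ in \eqref{micro} and divide by $N^d$. The limit is \eqref{in}.

\emph{Step 2: The interface states.} In a chart $U$, choose a $C^1$ function $g$ with $g=0$ and $\nabla g=n$ on $\Gamma$, and $\pm g>0$ on $U^\pm$. Along a sequence $\eps\to0$, the measures $\theta_\eps(\pm g(z))\,dz\,\pi_z$ converge to measures $\cH^d|_\Gamma(dz)\,\tau^\pm_z$. Testing \eqref{in} with $\varphi\,\chi(\pm g/\eps)$ gives \eqref{bd}.

\emph{Step 3: The layer.} Consider, for $z_N\in U$, the measures
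\[
N^{-d}\,\E\int\sum_x\delta_{(z_N,\;Ng(z_N),\;S_x\eta_t,\;S_x\xi_t)}\,dt .
\]
By \eqref{leb} and the coarea formula, the marginal of the first two coordinates converges to $\cH^d|_\Gamma(dz)\,ds$. So a vague limit has the form $\cH^d|_\Gamma(dz)\,ds\,\bar\mu_{z,s}$. Let $\mu_{z,s}$ be its $\eta$-marginal.

For bounded $s=Ng(z_N)$ and bounded $v\in\R^{1+d}$,
\[
Ng(z_N+v/N)=s+n\cdot v+o(1).
\]
So, for a.e. $s$, the phases seen from $(t,x)$ converge locally to the environment $s$. By finite speed of propagation, the evolution of a local function over a fixed time then converges, uniformly in the configuration, to its evolution in that environment. The limit is continuous in $(n,s)$ at a.e. $s$. We may therefore pass to the limit in the Markov property and in the shift of the summation index. By Fubini's theorem, $(\mu_{z,s})_s$ is a layer with normal $n(z)$ for a.e. $z$. The family $(\bar\mu_{z,s})_s$ satisfies the corresponding identities for the pair.

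\emph{Step 4: Admissibility.} Let $i$ be the phase $+$. For $s_0\ge0$ and $D$ large, use in \eqref{micro} the weight
\[
\Phi=\varphi(z_N)\Big[\chi\Big(\frac{Ng(z_N)-s_0}D\Big)-\chi\Big(\frac{g(z_N)}\eps\Big)\Big].
\]
For large $N$ it is nonnegative, and the windows that meet its support lie in phase $+$. Divide by $N^d$, let $N\to\infty$, and then let $\eps\to0$ along the sequence of Step 2. The terms containing $\nabla\varphi$ vanish, and the Taylor remainder is at most $CD^{-1}\int_\Gamma\varphi$. Since $\varphi$ is arbitrary, for a.e. $z$,
\[
\la\tau^+_z,q_+(\cdot,k)\ra\le\int\theta_D(s-s_0)\,\bar\mu_{z,s}(\bJ_+\cdot n)\,ds+\frac CD .
\]
This holds simultaneously for all rational $k,s_0,D$, and hence for all $s_0,D$.

Let $D\to\infty$ along a sequence that defines a far state $\sigma^+$. The limit points of the averaged pair laws are shift-invariant and stationary, with marginals $\int\nu^+_\rho\sigma^+(d\rho)$ and $\nu^+_k$. By Lemma \ref{bulk}, the right side tends to $\la\sigma^+,q_+(\cdot,k)\ra$. This is the first inequality in \eqref{dom}. The second is symmetric.
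\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{diss}, Theorem \ref{red} applies to any two limits given by Proposition \ref{exist}. So they all equal $\delta_\rho$ for a single function $\rho$. This proves \eqref{strong}. Since the rates are bounded and moves are conservative, the left side of \eqref{weak} is equicontinuous in $t$, in probability, for smooth $J$. Thus \eqref{strong} implies \eqref{weak}.

The empty and full configurations define layers. By Proposition \ref{diss}, $\mathcal G(n)$ is therefore a germ.

To see that it is complete, take the flat interface $n\cdot z=0$ and Riemann data $u$. Solutions with admissible states are unique. So $\rho$ is invariant under dilations and under spatial translations parallel to the interface, that is, $\rho$ is a function of $n\cdot z/t$. On each side it is a self-similar entropy solution of a one-dimensional conservation law with flux $f_\pm$. It is therefore a monotone Riemann fan, and its one-sided limits $k_\pm$ at the interface satisfy \eqref{fan}. By Step 2 of the preceding proof, these limits are the interface states. Hence $k\in\mathcal G(n)$.

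For a general interface, we use Panov's trace theorem \cite{Pa}. It states that, for a bounded entropy solution in a domain with $C^1$ boundary, the normal components of the Kruzkov entropy fluxes have strong traces, without any nondegeneracy assumption on the flux. Thus there are measurable functions $\rho_\pm$ on $\Gamma$ with
\[
\la\tau^\pm,q_\pm(\cdot,k)\ra=q_\pm(\rho_\pm,k)\quad\text{for all }k ;
\]
indeed, by strong convergence, any point in the support of $\tau^\pm_z$ serves. Both \eqref{bd} and \eqref{dom} involve $\tau$ only through these functions. So $(\rho_-,\rho_+)$ are interface states, and they belong to $\mathcal G(n)$ a.e. By Lemma \ref{A} they satisfy \eqref{cond}. Hence $\rho$ is the entropy solution.
\end{proof}

\begin{remark}
Let the interface be at rest, and let $f_\pm$ be strictly increasing and then strictly decreasing. Then the selection is described by one number, the capacity $A(K,0;n)$:
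\[
A(u;n)=\min\Big\{\max_{[0,u_-]}f_-,\ \max_{[u_+,K]}f_+,\ A(K,0;n)\Big\}.
\]
Indeed, the inequality $\le$ follows from \eqref{fan} and monotonicity. If $A(u;n)$ is smaller than the first two terms, then $k_-$ lies on the decreasing branch and $k_+$ on the increasing branch. So $k$ also solves the Riemann problem $(K,0)$.

For example, take an exclusion process with kernel $p$ and drift $b=\sum_vp(v)v$. Multiply by $\gamma$ the rates of the jumps that cross a hypersurface. Counting the attempted crossings gives $A(1,0;n)\le\gamma\sum_vp(v)(v\cdot n')_+$. Where $b\cdot n'>0$, this is less than $b\cdot n'/4$ for small $\gamma$. The macroscopic flux is then the same on both sides, yet the limit obeys a constraint as in \cite{CG} and is in general not the Kruzkov solution.
\end{remark}

\section{Characterization of the selected interface conditions}

Let $K=1$ and $d\ge2$. Fix two phases satisfying (H1)--(H2), so that their equilibria are the Bernoulli measures. They occupy the half-spaces $\{x_1\le0\}$ and $\{x_1\ge1\}$ of $\Z^d$. An \emph{interface rule} is a choice of a window and of rates $c(w,p)$ that leaves the two homogeneous dynamics unchanged. By Theorem \ref{main}, each rule selects an interface flux.

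\begin{theorem}\label{converse}
A function on $[0,1]^2$ is a uniform limit of interface fluxes selected by interface rules if and only if it is the interface flux of a complete germ.
\end{theorem}

\begin{proof}
A Hausdorff limit of complete germs is a complete germ, and \eqref{fan} passes to the limit. This proves necessity. Conversely, let $G$ be a complete germ and write $B=A_G$.

\emph{Step 1: The rule.} For $x'\in\Z^{d-1}$, consider the two \emph{columns} $\{1-m,\dots,0\}\times\{x'\}$ and $\{1,\dots,m\}\times\{x'\}$. Let $Z_-$ and $Z_+$ be their particle numbers, and put $u=(Z_-,Z_+)/m$. The rule consists of three kinds of moves.
\begin{itemize}
\item[(a)] The moves of each phase whose original window lies in its own half-space.
\item[(b)] At rate $M$, each column is shuffled: an ordering of its sites is chosen uniformly, and the particles are placed on the first sites.
\item[(c)] At rate $|B(u)|$, one particle is transferred between two facing columns, from $-$ to $+$ if $B(u)>0$ and in the other direction if $B(u)<0$.
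\end{itemize}
To realize (c), use for each level $b>0$ the map that transfers a particle when $B(u)\ge b$ and in any case repacks both columns in a fixed order. This map is well defined because $B(0,\cdot)\le0$ and $B(\cdot,1)\le0$. It preserves the order because $B$ is nondecreasing in $u_-$ and nonincreasing in $u_+$. Negative values of $B$ are treated symmetrically.

Take $M=m^3$, and let $\mathcal G_m$ be the selected germ. We claim that, for every $k\in G^*$,
\begin{equation}\label{claim}
\limsup_{m\to\infty}\ \sup_{v\in\mathcal G_m}\mathfrak D(v,k)\le0 .
\end{equation}

\emph{Step 2: A reference process.} Let $v\in\mathcal G_m$. Averaging its layer over one period in $s$ gives a stationary law for $\eta$, invariant under shifts in $x'$. From now on $u$ refers to the columns at $x'=0$. Given $\eps>0$, by averaging we can choose $\tilde k_\pm$ within $\eps$ of $k_\pm$ such that
\begin{equation}\label{ties}
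\mathbb P\big(|u_\pm-\tilde k_\pm|\le m^{-1/3}\big)\le Cm^{-1/3}/\eps .
\end{equation}

Define a process $\xi$ on $\{x_1\ge1\}$ as follows. It performs the moves (a) and (b) with the same clocks as $\eta$. It also performs the moves of phase $+$ whose window straddles the interface, using fresh independent Bernoulli$(\tilde k_+)$ values at the sites with $x_1\le0$. The Bernoulli$(\tilde k_+)$ measure is invariant for $\xi$. Let $r(\xi)$ be the mean rate at which the straddling moves increase the particle number $Z^\xi$ of the column at $x'=0$. This is a local function, and its mean is $f_+(\tilde k_+)$. By Ces\`aro averaging, we may take the pair $(\eta,\xi)$ stationary and invariant under shifts in $x'$.

Fix a bounded set of columns. With probability $1-O(m/M)$, each of them has been shuffled since the last move of another kind that touched any of them. On this event, $\eta$ and $\xi$ are ordered in each of these columns. Moreover, given all the particle numbers, these columns of $\xi$ are independent and uniformly distributed. Since $Z^\xi/m=\tilde k_++O(m^{-1/2})$ in $L^2$, the conditional mean of $r(\xi)$ given these numbers is $f_+(\tilde k_+)+o(1)$ in $L^1$.

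\emph{Step 3: The balance.} For large $D$, the mean of
\[
|Z_+-Z^\xi|+\sum_{x_1>m}\big(1-\chi(x_1/D)\big)\,|\eta-\xi|(x_1,0)
\]
is constant in time. We list the contributions to its derivative, using invariance in $x'$ to center the moves.
\begin{itemize}
\item Shuffles contribute nothing.
\item In an ordered column, the difference of the particle numbers has modulus $\sum|\eta-\xi|$. So, by \eqref{ct}, the moves (a) that touch columns contribute at most $O(m^2/M)$.
\item The other moves (a) contribute at most $O(1/D)$, minus the $\theta_D$-average of $\E\,\bJ_+\cdot e_1$. By Lemma \ref{bulk} and \eqref{dom}, the lower limit of this average as $D\to\infty$ is at least $q_+(v_+,\tilde k_+)$.
\item When $|Z_+-Z^\xi|>2R+1$, where $R$ is the radius of the original window, transfers and straddling moves contribute $\sgn(Z_+-Z^\xi)\,(B(u)-r(\xi))$. Otherwise they contribute $O(1)$.
\end{itemize}
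By \eqref{ties}, with probability $1-o(1)$ we have $|Z_+-Z^\xi|>2R+1$ and $\sgn(Z_+-Z^\xi)=\sgn(u_+-\tilde k_+)$. Hence, as $m\to\infty$ and uniformly in $v$,
\[
q_+(v_+,\tilde k_+)\le\E\big[\sgn(u_+-\tilde k_+)\big(B(u)-f_+(\tilde k_+)\big)\big]+o(1).
\]
The same argument on the other side gives
\[
q_-(v_-,\tilde k_-)\ge\E\big[\sgn(u_--\tilde k_-)\big(B(u)-f_-(\tilde k_-)\big)\big]-o(1).
\]
Since $k\in G^*$, we have $f_\pm(\tilde k_\pm)=B(\tilde k)+O(\eps)$. Subtracting the two inequalities,
\[
\mathfrak D(v,k)\le\E\big[\big(\sgn(u_+-\tilde k_+)-\sgn(u_--\tilde k_-)\big)\big(B(u)-B(\tilde k)\big)\big]+C\eps+o(1).
\]
The expectation is nonpositive by the monotonicity of $B$. This proves \eqref{claim}.

\emph{Step 4: Convergence.} Fix Riemann data $\bar u$, and let $k^m\in\mathcal G_m$ satisfy \eqref{fan} for $\bar u$. Any limit point $k$ of $(k^m)$ satisfies \eqref{fan}. By \eqref{claim} and Lemma \ref{A}(ii), it belongs to $G^*$. Hence $A_{\mathcal G_m}(\bar u)\to A_{G^*}(\bar u)=B(\bar u)$. The convergence is uniform by the Lipschitz bound in Lemma \ref{A}(i).
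\end{proof}

\begin{thebibliography}{99}
\bibitem{AMV} Adimurthi, S. Mishra and G.~D. Veerappa Gowda, Optimal entropy solutions for conservation laws with discontinuous flux-functions, J. Hyperbolic Differ. Equ. 2 (2005).
\bibitem{AC} B. Andreianov and C. Canc\`es, On interface transmission conditions for conservation laws with discontinuous flux of general shape, J. Hyperbolic Differ. Equ. 12 (2015).
\bibitem{AKR} B. Andreianov, K.~H. Karlsen and N.~H. Risebro, A theory of $L^1$-dissipative solvers for scalar conservation laws with discontinuous flux, Arch. Ration. Mech. Anal. 201 (2011).
\bibitem{AP} E. Audusse and B. Perthame, Uniqueness for scalar conservation laws with discontinuous flux via adapted entropies, Proc. Roy. Soc. Edinburgh Sect. A 135 (2005).
\bibitem{B04} C. Bahadoran, Blockage hydrodynamics of one-dimensional driven conservative systems, Ann. Probab. 32 (2004).
\bibitem{B12} C. Bahadoran, Hydrodynamics and hydrostatics for a class of asymmetric particle systems with open boundaries, Comm. Math. Phys. 310 (2012).
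\bibitem{BGRS} C. Bahadoran, H. Guiol, K. Ravishankar and E. Saada, Euler hydrodynamics for attractive particle systems in random environment, Ann. Inst. Henri Poincar\'e Probab. Stat. 50 (2014).
\bibitem{BGS} J. Butt, N. Georgiou and E. Scalas, Hydrodynamic limits for TASEP with space-time discontinuities, arXiv:2605.13512.
\bibitem{CEK} G.-Q. Chen, N. Even and C. Klingenberg, Hyperbolic conservation laws with discontinuous fluxes and hydrodynamic limit for particle systems, J. Differential Equations 245 (2008); arXiv:0710.0271.
\bibitem{CG} R.~M. Colombo and P. Goatin, A well posed conservation law with a variable unilateral constraint, J. Differential Equations 234 (2007).
\bibitem{CR} P. Covert and F. Rezakhanlou, Hydrodynamic limit for particle systems with nonconstant speed parameter, J. Statist. Phys. 88 (1997).
\bibitem{CT} M.~G. Crandall and L. Tartar, Some relations between nonexpansive and order preserving mappings, Proc. Amer. Math. Soc. 78 (1980).
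\bibitem{CDDG} G. Crasta, V. De Cicco, G. De Philippis and F. Ghiraldin, Structure of solutions of multidimensional conservation laws with discontinuous flux and applications to uniqueness, Arch. Ration. Mech. Anal. 221 (2016).
\bibitem{DiP} R.~J. DiPerna, Measure-valued solutions to conservation laws, Arch. Rational Mech. Anal. 88 (1985).
\bibitem{GKS} N. Georgiou, R. Kumar and T. Sepp\"al\"ainen, TASEP with discontinuous jump rates, ALEA 7 (2010).
\bibitem{GPV} M.~Z. Guo, G.~C. Papanicolaou and S.~R.~S. Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions, Comm. Math. Phys. 118 (1988).
\bibitem{Ho} R. Holley, Free energy in a Markovian model of a lattice spin system, Comm. Math. Phys. 23 (1971).
\bibitem{LP} G. Last and M. Penrose, Lectures on the Poisson Process, Cambridge University Press, 2017.
\bibitem{Li} T.~M. Liggett, Interacting Particle Systems, Springer, 1985.
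\bibitem{Ot} F. Otto, Initial-boundary value problem for a scalar conservation law, C. R. Acad. Sci. Paris S\'er. I 322 (1996).
\bibitem{Pa} E.~Yu. Panov, Existence of strong traces for quasi-solutions of multidimensional conservation laws, J. Hyperbolic Differ. Equ. 4 (2007).
\bibitem{Re} F. Rezakhanlou, Hydrodynamic limit for attractive particle systems on $\Z^d$, Comm. Math. Phys. 140 (1991).
\bibitem{Se} T. Sepp\"al\"ainen, Hydrodynamic profiles for the totally asymmetric exclusion process with a slow bond, J. Statist. Phys. 102 (2001).
\bibitem{Sz} A. Szepessy, Measure-valued solutions of scalar conservation laws with boundary conditions, Arch. Rational Mech. Anal. 107 (1989).
\end{thebibliography}

\end{document}
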